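\documentclass[11pt]{article}

\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{microtype}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Prb}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\eps}{\varepsilon}
\newcommand{\Inf}{\operatorname{Inf}}
\newcommand{\ind}{\operatorname{ind}}
\newcommand{\norm}[1]{\lVert#1\rVert}

\title{Greedy Has High Degree: Independent Sets and\\
Induced Matchings Below the Half-Optimal Threshold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
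For independent sets and induced matchings in $G(n,d/n)$ with $d$ fixed, low-degree polynomials reach half the optimum and no more, exactly as the greedy algorithm does. We show that this agreement breaks down badly when $d$ grows. In $G(n,n^{-\beta})$, for any fixed $\beta\in(0,1)$, a polynomial that finds \emph{any constant fraction} of the optimum must have degree $n^{\Omega(1/\log\log n)}$, although greedy finds half of it in linear time.

More generally, let $d=np$ and $p\le1/\log d$. For solution sizes $k$ up to the greedy threshold, we show that the logarithm of the required degree is $\min\{pk,\log(1/p)\}$, up to a factor $O(\log\log d)$. The lower bound allows arbitrary rounding and small success probability. It also gives nearly logarithmic depth lower bounds for polynomial-size circuits in this easy phase.

The lower bound follows from a statement about the random graph alone: however a large independent set is selected, it cannot be predicted from a copy of the graph with a small fraction of the edges deleted. We prove this by \emph{noise doubling}. A two-dimensional array of correlated instances turns a predictor into one that tolerates twice the noise, and a container lemma keeps its list of guesses short.
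\end{abstract}

\tableofcontents

\section{Introduction}

Lower bounds against low-degree polynomials are a main source of evidence that a random optimization problem is hard. The evidence is persuasive because these polynomials usually match the best known algorithms. The standard example is the largest independent set problem in the sparse Erd\H{o}s--R\'enyi graph $G(n,d/n)$. The optimum is about $2n\log d/d$~\cite{Fri90}, greedy reaches half of it, and Wein~\cite{Wei21} proved that low-degree polynomials reach this half and no more. Dhawan, K{\i}z{\i}lda\u{g}, Maitra, Mao, and Wee~\cite{DKMMW26} recently established the same picture for \emph{induced matchings}, which are sets of disjoint edges whose endpoints span no further edge.

Greedy remains half-optimal as the graph gets denser. The polynomials in these works, however, are built for fixed $d$, and their degree is an unspecified function of $d$. For $G(n,1/2)$, it was conjectured at an AIM workshop that degree $o(\log^2n)$ is too small to match greedy; see~\cite[Conjecture~1.2]{DDKMS26}. For the intermediate range $1/n\ll p\ll1$, the authors of~\cite{DKMMW26} point out the absence of both constructions and lower bounds.

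Let $G\sim G(n,p)$ with $0<p\le1/2$, and set
\begin{equation}\label{eq:params}
 d=np,\qquad \mu=-\log(1-p)\in[p,\,1.4p],\qquad L=\frac{\log d}{\mu}.
\end{equation}
Logarithms are natural unless a base is shown. For large $d$, the largest independent set has about $2L$ vertices and the largest induced matching has about $L$ edges~\cite{Fri90,CDKS21}. Greedy finds half of each. We study the following question.
\begin{center}
\emph{What degree does a polynomial need in order to do as well as greedy?}
\end{center}
The usual heuristic identifies polynomial time with logarithmic degree~\cite{Wei25}. We prove that the true answer is almost exponentially larger.

\paragraph{Why greedy is sensitive}
Here is a heuristic for the answer. Run greedy on two graphs that differ in a fraction $\tau$ of their edges. A vertex accepted in only one run blocks a fraction $p$ of the later candidates in that run alone. The number of disagreements therefore grows by a constant factor each time $1/p$ vertices are accepted, and the runs separate at size about $\log(1/\tau)/p$. A polynomial of degree $D$ barely notices noise $\tau\ll1/D$, so it should be able to follow greedy only up to size about $(\log D)/p$. This reasoning concerns one algorithm. Our main result is that no other way of choosing an independent set does much better.

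\subsection{Overview of contributions}

\paragraph{The degree of the easy phase}
Our first result applies to both independent sets and induced matchings.

\begin{theorem}[Informal, see Theorems~\ref{thm:upper} and~\ref{thm:lower}]
Let $p\le1/\log d$, let $k$ be below the greedy threshold with $pk$ large, and put $m=\min\{pk,\log(1/p)\}$. The least degree $D^*$ of a polynomial that finds a solution of size $k$ satisfies
\[
 \Omega\Bigl(\frac{m}{\log\log d}\Bigr)\le\log(2D^*)\le O(m).
\]
\end{theorem}

\noindent Three cases are worth recording.
\begin{itemize}
\item For $p=n^{-\beta}$ and $k=\alpha L$, with any fixed $\alpha>0$, the degree must be at least $n^{\Omega(1/\log\log n)}$.
\item At the same densities, polylogarithmic degree reaches only size $O((\log\log n)^2/p)$. Greedy reaches order $(\log n)/p$.
\item For large fixed $d$ and bounded normalization, the degree needed for half-optimality lies between $d^{\Omega(1/\log\log d)}$ and $d^{O(1)}$.
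\end{itemize}
So at intermediate densities the low-degree method predicts hardness throughout a phase that is solved in linear time. The failure occurs on the canonical problem of the area, with no algebraic structure and no special input distribution.

\paragraph{Unpredictability}
The lower bound comes from a theorem that does not mention polynomials.

\begin{theorem}[Informal, see Theorem~\ref{thm:predict}]
Fix any rule that selects an independent set $I(G)$. Delete a fraction $\tau$ of the edges of $G$, where $\tau\ge p^{c/\log\log d}$, and use what remains to write down a list of $\operatorname{polylog}(d)/p$ vertices. With high probability, the list contains only $O(\log(1/\tau)\log\log d)/p$ vertices of $I(G)$.
\end{theorem}

It also yields circuit lower bounds. At polynomial densities, polynomial-size circuits need depth $\Omega(\log n/(\log\log n)^2)$ to find any constant fraction of the optimum (Corollary~\ref{cor:circuits}).

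\begin{remark}
Our upper and lower bounds on $\log D^*$ differ by a factor $\log\log d$. We believe that this factor can be removed, which would give $D^*=n^{\Theta(1)}$ for $p=n^{-\beta}$, but we have not proved this. The lower bound is informative only when $\log(1/p)\gg\log\log d$, so it says nothing about $p=1/2$. We have made no attempt to optimize constants.
\end{remark}

\subsection{Proof techniques}

\paragraph{Noise doubling}
Suppose that a short list computed from a thinned copy of $G$ captures much of $I(G)$. We build a list that captures almost as much from a copy thinned twice as heavily. Two independent thinnings of $G$ can be written as $G_0\cup S$ and $G_0\cup T$, where $G_0$, $S$, and $T$ are independent. The new predictor sees only $G_0$. It invents polylogarithmically many values of $S$ and $T$, and takes the union of the resulting lists.

To analyze it, arrange the values of $S$ as rows and those of $T$ as columns. Each cell is a graph with its own independent set. Suppose that in every cell this set has many vertices found only in the list of its row, and many found only in the list of its column. Then each cell certifies many non-edges of $G_0$, and different cells certify different ones. The number of non-edges is quadratic in the side of the array, while the number of vertices involved is linear. A first-moment bound rules this out. Hence in some cell the lists of the \emph{other} rows and columns miss only $O(\log\log d)/p$ vertices, and by symmetry we may take this cell to be the true input.

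\paragraph{Containers}
Taking unions makes the list longer, so the step cannot yet be iterated. The same first-moment bound gives a remedy. The independent sets inside any short list are nearly covered by a small family of much shorter lists. Guessing one member of this family restores the original length.

\paragraph{Low-degree hardness}
After $\log_2(1/\tau)$ doublings, the predictor is blind to a constant fraction of the edges, and then its list contains no large independent set. A polynomial of degree $D$ supplies a predictor for $\tau\approx1/D$, which gives $pk=O(\log D\cdot\log\log d)$. Each doubling raises the success probability to a polylogarithmic power. We can afford this until the probability falls to $e^{-1/p}$, and this is the source of the term $\log(1/p)$.

\paragraph{Low-degree achievability}
We bound the total influence of random-order greedy, and of exhaustive search, and truncate their Fourier expansions. No tree approximation is needed.

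\subsection{Prior work}

\paragraph{Barriers above the greedy threshold}
The overlap gap property of Gamarnik and Sudan~\cite{GS17} led to sharp bounds for local algorithms~\cite{RV17} and low-degree polynomials~\cite{Wei21,DKMMW26}, to strong low-degree hardness~\cite{HS25}, and to circuit depth bounds~\cite{GJW24}. All of these apply to solutions larger than those of greedy. We borrow from this literature the use of correlated instances, and of Jensen's inequality to make an algorithm succeed on all of them at once. Our instances form a two-dimensional array, and the obstruction is used repeatedly to improve a predictor. A different argument against stable algorithms that avoids overlap gaps appears in~\cite{GHLS26}.

\paragraph{Below the greedy threshold}
Gamarnik, K{\i}z{\i}lda\u{g}, and Warnke~\cite{GKW25} showed that greedy itself is unstable. The AIM conjecture, a weaker form of which was proved at the workshop (see~\cite{DDKMS26}), concerns degree $o(\log^2n)$. We know of no earlier superpolylogarithmic degree bound below the greedy threshold. Other limits of hardness heuristics include an easy problem with an overlap gap~\cite{LS24} and a counterexample to the low-degree conjecture for testing~\cite{Mao26}.

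\paragraph{Round elimination and containers}
Our induction resembles round elimination in distributed computing, which goes back to Linial~\cite{Lin92}. Closest in spirit is the recent lower bound of Khoury and Schild~\cite{KS26} for maximal independent sets. It also exploits the absence of large empty bipartite subgraphs in a random graph, but removes communication rounds on a constructed instance. Graph containers are due to Kleitman and Winston~\cite{KW82}. We need a family whose size does not grow with $1/p$, and we prove such a version directly.

\paragraph{Stability of greedy}
Our constructions combine the stability of random-order greedy, due to Censor-Hillel, Haramaty, and Karnin~\cite{CHK16}, with the maximality principle of~\cite{DKMMW26}. Huang and Sellke~\cite{HS25} likewise obtained low-degree upper bounds, for spin glasses, by truncating a noise-stable function.

\subsection{Organization}
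Section~\ref{sec:models} gives the models and formal statements. Section~\ref{sec:predict} proves the unpredictability theorem. Section~\ref{sec:upper} constructs the polynomials, and Section~\ref{sec:lower} derives the lower bounds for polynomials and circuits.

\section{Models and results}\label{sec:models}

\subsection{Unpredictability}

Give each pair of vertices an independent Poisson number of \emph{tokens} with mean $\mu$, and let $G$ consist of the pairs that hold a token. Then $G\sim G(n,p)$. Keep each token independently with probability $e^{-\tau}$, and let $G^\tau$ consist of the pairs that hold a kept token. Thus $G^\tau$ is $G$ with roughly a fraction $\tau$ of its edges deleted. By Poisson thinning, the graph formed by the discarded tokens is independent of $G^\tau$.

\begin{definition}
A \emph{selection rule} is a map $I$ that assigns to each graph on $[n]$ an independent set of that graph. A \emph{$B$-predictor} is a map $P$ that assigns to each graph on $[n]$ a set of at most $B/p$ vertices.
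\end{definition}

Neither map is subject to any computational restriction.

\begin{theorem}\label{thm:predict}
There are absolute constants $C$ and $d_0$ for which the following holds. Let $p\le1/2$ and $d\ge d_0$. Let $0<\tau\le1/2$, $B\ge(\log d)^3$, and $H\ge1$ satisfy
\begin{equation}\label{eq:budget}
 (H+B^3)\,\tau^{-C\log\log d}\le1/p.
\end{equation}
Then, for every selection rule $I$ and every $B$-predictor $P$,
\[
 \Prb\Bigl[\,|I(G)\cap P(G^\tau)|\ge\frac Cp\Bigl(\log\frac1\tau\cdot\log\log d+\log B\Bigr)\Bigr]<e^{-H}.
\]
\end{theorem}

\subsection{Low-degree achievability}

We treat the two problems together. An \emph{item} is a vertex in the independent set problem and a pair of vertices in the induced matching problem. Vertices are always \emph{present}, and a pair is present if it is an edge of $G$. Two distinct items \emph{conflict} if they share a vertex or are joined by an edge of $G$. A \emph{solution} is a set of present items with no conflicts.

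A \emph{random polynomial} $f$ of degree at most $D$ gives each item $j$ a score $f_j(G)$. Each score is a polynomial of degree at most $D$ in the edge indicators, with coefficients that depend on a seed independent of $G$. Probabilities and expectations include the seed. We use the rounding of~\cite{Wei21,DKMMW26}.

\begin{definition}
Let $A$ be the set of present items with score at least $1$, and let $\tilde A$ consist of those members of $A$ that conflict with no other member. Let $U$ be the set of items with score in $(1/2,1)$. We call $f$ a \emph{$(k,\eta,\gamma)$-optimizer} if $\E\norm{f(G)}^2\le\gamma k$ and, with probability at least $1-\eta$, both $|\tilde A|\ge k$ and $|A\setminus\tilde A|+|U|\le\eta k$.
\end{definition}

\begin{theorem}\label{thm:upper}
Let $a=1$ for independent sets and $a=1/2$ for induced matchings. For every $\eps\in(0,1/4]$ and $\eta\in(0,1)$ there is a $t_0$ with the following property. If $p\le1/2$ and $k$ is an integer with $t_0/p\le k\le(a-\eps)L$, then there is a $(k,\eta,64)$-optimizer of degree at most $\min\{e^{50pk},\,k^4\}$.
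\end{theorem}

\subsection{Low-degree barrier}

The lower bound holds under a much weaker notion of success, which permits any rounding procedure that selects among the high-scoring items.

\begin{definition}
A random polynomial $f$ is a \emph{$(k,\delta,\gamma)$-cover} if $\E\norm{f(G)}^2\le\gamma k$ and, with probability at least $\delta$, the set $\{j:f_j(G)\ge1\}$ contains a solution of size $k$.
\end{definition}

Every $(k,\eta,\gamma)$-optimizer is a $(k,1-\eta,\gamma)$-cover.

\begin{theorem}\label{thm:lower}
There are absolute constants $c>0$ and $d_0$ for which the following holds in both problems. Let $p\le1/2$, $d\ge d_0$, $D,\gamma\ge1$, and $\delta\in(0,1]$. If a random polynomial of degree at most $D$ is a $(k,\delta,\gamma)$-cover, then
\[
 \log\frac{2D\gamma}{\delta}\ge c\,\frac{\min\{pk,\,\log(1/p)\}}{\log\log d}.
\]
\end{theorem}

If $p\le1/\log d$ and $k\le L$, then $\log k\le2\log(1/p)$. In that range, Theorems~\ref{thm:upper} and~\ref{thm:lower} match up to a factor $O(\log\log d)$ in the exponent.

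\subsection{Circuit barrier}

Our circuits use NOT gates and unbounded fan-in AND and OR gates. They read the edge indicators and output one bit for each vertex.

\begin{corollary}\label{cor:circuits}
Fix $\alpha,\beta>0$, and let $p\in[n^{-1+\beta},n^{-\beta}]$ be a power of $1/2$. Suppose that a circuit of size $N\ge n^2$ and depth $h\ge1$ outputs an independent set of size at least $\alpha L$ with probability at least $1/2$. Then
\[
 h\log\log N=\Omega_{\alpha,\beta}\Bigl(\frac{\log n}{\log\log n}\Bigr).
\]
\end{corollary}

In particular, constant depth requires size $\exp(n^{\Omega(1/\log\log n)})$.

\section{Unpredictability: proof of Theorem~\ref{thm:predict}}\label{sec:predict}

Throughout this section, $d$ exceeds a large absolute constant and the selection rule $I$ is fixed. Put
\[
 b=(\log d)^3,\qquad \Delta=\frac{3000\log b}{p},\qquad
 \pi(\tau,k)=\max_P\ \Prb\bigl[|I(G)\cap P(G^\tau)|\ge k\bigr],
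\]
where the maximum is over $b$-predictors. We may let predictors use independent randomness, since some fixed value of that randomness does at least as well. The theorem follows from three propositions.

\begin{proposition}[Shortening]\label{prop:shorten}
Let $\tau\le1$, $B\ge b$, and $1\le H\le1/p$. If a $B$-predictor $P$ satisfies $\Prb[|I(G)\cap P(G^\tau)|\ge k]\ge e^{-H}$, then
\[
 \pi\bigl(\tau,\ k-700(\log B)/p\bigr)\ge e^{-H-B^3}.
\]
\end{proposition}

\begin{proposition}[Doubling]\label{prop:double}
Let $\tau\le1/2$ and $1\le H\le b^{-10}/p$. If $\pi(\tau,k)\ge e^{-H}$, then $\pi(2\tau,k-\Delta)\ge e^{-b^{10}H}$.
\end{proposition}

\begin{proposition}[Constant noise]\label{prop:end}
If $\tau\ge1/2$, then $\pi(\tau,\Delta)<e^{-1/p}$.
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:predict}]
Take $C=30000$, let $k$ be the threshold in the theorem, and suppose that the probability there is at least $e^{-H}$. By~\eqref{eq:budget} we have $H\le1/p$, so Proposition~\ref{prop:shorten} gives
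\[
 \pi(\tau,k_0)\ge e^{-H_0},\qquad k_0=k-700(\log B)/p,\qquad H_0=H+B^3.
\]
Let $R$ be the least integer with $2^R\tau>1/2$. Then $1\le R\le\log_2(1/\tau)$, and hence $b^{10R}\le\tau^{-44\log\log d}$. By~\eqref{eq:budget}, $b^{10R}H_0\le1/p$. We may therefore apply Proposition~\ref{prop:double} $R$ times, and we obtain
\[
 \pi(2^R\tau,\ k_0-R\Delta)\ge e^{-b^{10R}H_0}\ge e^{-1/p}.
\]
On the other hand, $(R+1)\Delta\le26000\log(1/\tau)(\log\log d)/p\le k_0$. Thus $k_0-R\Delta\ge\Delta$, which contradicts Proposition~\ref{prop:end}.
\end{proof}

\subsection{Forbidden structures}

For $i\ge0$, define
\[
 B_i=b^{(4/3)^i},\qquad s_i=\Bigl\lceil\frac{100\log B_i}{p}\Bigr\rceil,\qquad r_i=\lceil B_i\log d\rceil.
\]
Note that $s_i\le101(\log B_i)/p$ and $r_i\le2B_i^{4/3}$. A family of vertex sets \emph{covers} a pair of vertices if some member contains both.

\begin{definition}
A graph on $[n]$ is \emph{tame} if the following holds for every $i\ge1$. Whenever $r_i$ independent sets, each of size at most $2s_i$, lie in a common set of at most $B_i/p$ vertices, they cover fewer than $r_is_i^2/8$ distinct pairs.
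\end{definition}

\begin{lemma}\label{lem:tame}
If $\tau\le1$, then $G^\tau$ is tame with probability at least $1-e^{-2/p}$.
\end{lemma}

\begin{proof}
Fix $i$ and omit it from the notation. We may take the common set $Q$ to have size exactly $\min\{n,\lfloor B/p\rfloor\}$. If $|Q|=n$, there is one choice of $Q$. Otherwise there are at most
\[
 (enp/B)^{B/p}\le d^{B/p}\le e^{r/p}
\]
choices. The number of subsets of $Q$ of size at most $2s$ is at most $B^{2s}$. Indeed, it is at most $(e|Q|/2s)^{2s}$ if $2s\le|Q|$, and at most $2^{2s}$ otherwise.

Each pair is a non-edge of $G^\tau$ independently, with probability $\exp(-e^{-\tau}\mu)\le e^{-p/3}$. The probability that tameness fails at index $i$ is therefore at most
\[
 \exp\Bigl(\frac rp+2rs\log B-\frac{prs^2}{24}\Bigr).
\]
Since $ps\ge100\log B$, we have $ps^2/24\ge4s\log B$ and $1/p\le s\log B$. So this probability is at most $e^{-rs\log B}\le e^{-B_i/p}$. The sum over $i\ge1$ is at most $e^{-2/p}$, because $b$ is large.
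\end{proof}

\subsection{Proof of Proposition~\ref{prop:shorten}: containers}

\begin{lemma}\label{lem:containers}
Let $\Gamma$ be tame, let $i\ge0$, and let $|Q|\le B_i/p$. There is a family $\mathcal C$ of at most $\exp(B_i^2)$ vertex sets, each of size at most $b/p$, with the following property. For every independent set $J\subseteq Q$ of $\Gamma$, some $K\in\mathcal C$ satisfies $|J\setminus K|\le500(\log B_i)/p$.
\end{lemma}

\begin{proof}
We use induction on $i$. For $i=0$, take $\mathcal C=\{Q\}$. Let $i\ge1$, and write $B,s,r$ for $B_i,s_i,r_i$.

Choose independent sets $U_1,U_2,\ldots\subseteq Q$ of size $s$ for as long as possible, requiring each to cover at least $s^2/8$ pairs not covered by its predecessors. By tameness, fewer than $r$ sets are chosen. At the end, every independent $s$-subset of $Q$ has fewer than $s^2/8\le\frac12\binom s2$ uncovered pairs.

Let $J\subseteq Q$ be independent with $|J|\ge s$. Averaging over its $s$-subsets shows that at least half of its pairs are covered. Hence some $U_j$ satisfies
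\[
 \binom{|J\cap U_j|}{2}\ge\frac1{2r}\binom{|J|}{2},
 \qquad\text{and so}\qquad |J\cap U_j|\ge\frac{|J|}{\sqrt{2r}}.
\]
Remove $U_j$ from $J$, and repeat while at least $s$ vertices remain. This stops within $\ell=\lceil\sqrt{2r}\log B\rceil$ steps, since after $\ell$ steps at most $|Q|/B\le1/p<s$ vertices would be left.

Consequently, every independent set $J\subseteq Q$ has $|J\setminus Q'|<s$ for some union $Q'$ of at most $\ell$ of the sets $U_j$. There are at most $2^r$ such unions, and each has size at most
\[
 s\ell\le\frac{101\log B}{p}\bigl(2B^{2/3}\log B+1\bigr)\le\frac{B^{3/4}}p=\frac{B_{i-1}}p.
\]
Apply the induction hypothesis to each $Q'$, and let $\mathcal C$ be the union of the resulting families. Then $|\mathcal C|\le2^r\exp(B^{3/2})\le\exp(B^2)$. A container $K$ for $J\cap Q'$ satisfies
\[
 |J\setminus K|\le s+500(\log B_{i-1})/p\le(101+375)(\log B)/p.\qedhere
\]
\end{proof}

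\begin{proof}[Proof of Proposition~\ref{prop:shorten}]
Let $i$ be least with $B_i\ge B$, so that $B_i\le B^{4/3}$. If $G^\tau$ is tame, the new predictor applies Lemma~\ref{lem:containers} with $\Gamma=G^\tau$ and $Q=P(G^\tau)$, and returns a uniformly random member of $\mathcal C$. Otherwise it returns $\varnothing$.

By Lemma~\ref{lem:tame}, with probability at least $e^{-H}-e^{-2/p}\ge e^{-H}/2$, the graph $G^\tau$ is tame and $J=I(G)\cap Q$ has at least $k$ vertices. The set $J$ is independent in $G^\tau$, since $G^\tau\subseteq G$. On this event, with conditional probability at least $\exp(-B^{8/3})$, the chosen container misses at most $500(\log B_i)/p\le700(\log B)/p$ vertices of $J$. Finally, $\frac12\exp(-H-B^{8/3})\ge\exp(-H-B^3)$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:double}: doubling the noise}

Let $M=\lceil b^2\rceil$. Since $B_4=b^{256/81}$ and $\log d=b^{1/3}$, we have
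\begin{equation}\label{eq:M}
 2Mb\le B_4\qquad\text{and}\qquad r_4\le M^2.
\end{equation}

\begin{lemma}\label{lem:grid}
Let $\Gamma$ be tame, and let $X_1,\dots,X_M,Y_1,\dots,Y_M$ be vertex sets of size at most $b/p$. For $i,j\in[M]$, let $I_{ij}$ be an independent set of $\Gamma$ with $|I_{ij}\cap X_i|\ge k$ and $|I_{ij}\cap Y_j|\ge k$. Put
\[
 Q_{ij}=\bigcup_{i'\ne i}X_{i'}\ \cup\ \bigcup_{j'\ne j}Y_{j'}.
\]
Then $|I_{ij}\cap Q_{ij}|\ge k-s_4$ for some $i,j$.
\end{lemma}

\begin{proof}
Write $s=s_4$, and suppose that the conclusion fails. For each $(i,j)$ we can then choose $s$-element sets
\[
 U_{ij}\subseteq(I_{ij}\cap X_i)\setminus Q_{ij},\qquad
 V_{ij}\subseteq(I_{ij}\cap Y_j)\setminus Q_{ij}.
\]
A vertex of $U_{ij}$ lies in $X_i$ and in no other $X_{i'}$, so it determines $i$. Likewise, a vertex of $V_{ij}$ determines $j$. The products $U_{ij}\times V_{ij}$ are therefore pairwise disjoint. Each contains at least $s(s-1)$ ordered pairs of distinct vertices.

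By~\eqref{eq:M}, we can pick $r_4$ cells $(i,j)$. The corresponding sets $U_{ij}\cup V_{ij}$ are independent, have size at most $2s$, and lie in a common set of at most $2Mb/p\le B_4/p$ vertices. They cover at least $r_4s(s-1)/2\ge r_4s^2/8$ distinct pairs. This contradicts tameness.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:double}]
Let $P$ be a $b$-predictor that attains $\pi(\tau,k)$. Thin the tokens twice, independently, each time with parameter $\tau$. Let $G_0,S,T,W$ be the graphs formed by the tokens kept both times, only the first time, only the second time, and neither time. By Poisson thinning, these four graphs are independent. Their union is $G$, the two thinned copies are $G_0\cup S$ and $G_0\cup T$, and $(G_0,G)$ has the law of $(G^{2\tau},G)$.

Call $(G_0,S,T,W)$ \emph{good} if each of $P(G_0\cup S)$ and $P(G_0\cup T)$ contains at least $k$ vertices of $I(G)$. Given the tokens, the two thinned copies are independent and identically distributed. By Jensen's inequality, the quadruple is good with probability at least $\pi(\tau,k)^2\ge e^{-2H}$.

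Now take one copy of $G_0$, copies $S_1,\dots,S_M$ of $S$, copies $T_1,\dots,T_M$ of $T$, and copies $W_{ij}$ of $W$ for $i,j\in[M]$, all independent. Let $\phi(S,T)$ be the probability over $W$ of being good, with $G_0$ held fixed. Given $G_0$, the probability that all $M^2$ quadruples $(G_0,S_i,T_j,W_{ij})$ are good is
\[
 \E\prod_{i,j}\phi(S_i,T_j)
 =\E\Bigl(\E_T\prod_i\phi(S_i,T)\Bigr)^{M}
 \ge\Bigl(\E_T\bigl(\E_S\,\phi(S,T)\bigr)^M\Bigr)^{M}
 \ge(\E\phi)^{M^2},
\]
by two more applications of Jensen's inequality. Averaging over $G_0$ and applying it once again, we find that all the quadruples are good with probability at least $e^{-2M^2H}$. We have $2M^2H\le8b^4H\le1/p$ and $2\tau\le1$. So by Lemma~\ref{lem:tame}, with probability at least $\frac12e^{-2M^2H}$ they are all good and $G_0$ is tame.

On this event, Lemma~\ref{lem:grid} applies with $\Gamma=G_0$ and
\[
 X_i=P(G_0\cup S_i),\qquad Y_j=P(G_0\cup T_j),\qquad
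 I_{ij}=I(G_0\cup S_i\cup T_j\cup W_{ij}).
\]
All cells have the same law, so
\[
 \Prb\bigl[|I_{11}\cap Q_{11}|\ge k-s_4\bigr]\ge\frac{e^{-2M^2H}}{2M^2}\ge e^{-9b^4H}.
\]
The set $Q_{11}$ depends only on $G_0$ and on the graphs $S_i,T_j$ with $i,j\ge2$. The latter are independent of $(G_0,S_1,T_1,W_{11})$, so a predictor that sees $G_0$ can sample them itself. Also $|Q_{11}|\le2(M-1)b/p\le2b^3/p$. Thus $Q_{11}$ is a randomized $2b^3$-predictor at noise $2\tau$.

Apply Proposition~\ref{prop:shorten} to it, with $9b^4H\le1/p$ in place of $H$. The total loss in size is $s_4+700\log(2b^3)/p\le\Delta$. The resulting probability is at least $\exp(-9b^4H-8b^9)\ge\exp(-b^{10}H)$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:end}: constant noise}

Let $S$ be the graph of discarded tokens. It is independent of $P(G^\tau)$. Each pair is a non-edge of $S$ independently, with probability $\exp(-(1-e^{-\tau})\mu)\le e^{-p/3}$. The set $I(G)$ is independent in $S$, since $S\subseteq G$. Let $s=s_0\le\Delta$. If $|I(G)\cap P(G^\tau)|\ge\Delta$, then $P(G^\tau)$ contains an $s$-set that spans no edge of $S$. For a $b$-predictor, this has probability at most
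\[
 \Bigl(\frac{eb}{ps}\Bigr)^{s}e^{-ps(s-1)/6}\le b^se^{-ps^2/12}\le b^{-7s}<e^{-1/p}.\eqno\square
\]

\section{Low-degree achievability: proof of Theorem~\ref{thm:upper}}\label{sec:upper}

We first record two standard facts. Let $\ind(G)$ be the independence number of $G$. It bounds the size of a solution in either problem, as one can take one endpoint from each edge of an induced matching. For large $d$ and every integer $j\ge3(\log d)/p$,
\begin{equation}\label{eq:firstmoment}
 \Prb[\ind(G)\ge j]\le(en/j)^je^{-pj(j-1)/2}\le e^{-j}.
\end{equation}
In particular, $\E\ind(G)\le4(\log d)/p$.

Next, a vector-valued function $y$ of $G$ has an orthonormal $p$-biased Fourier expansion $y=\sum_F\hat y(F)\chi_F$, indexed by sets $F$ of pairs~\cite[Chapter~8]{OD14}. Its total influence is
\[
 \Inf(y)=p(1-p)\sum_e\E\norm{y(G+e)-y(G-e)}^2=\sum_F|F|\,\norm{\hat y(F)}^2.
\]
Here $G+e$ and $G-e$ denote $G$ with the pair $e$ made present or absent. The truncation $y^{\le D}$ to degree $D$ satisfies
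\begin{equation}\label{eq:truncate}
 \E\norm{y-y^{\le D}}^2\le\Inf(y)/D,\qquad \E\norm{y^{\le D}}^2\le\E\norm y^2.
\end{equation}
If $y$ depends on a seed, we truncate for each seed and average these bounds.

We also use two published results.
\begin{itemize}
\item \cite[Proposition~3.1]{DKMMW26}: Fix $\eps\in(0,1/2)$. If $p\le1/2$ and $n,d$ are large in terms of $\eps$, then with probability $1-\exp(-\Omega(n^\eps))$ every maximal induced matching has at least $(1/2-\eps)L$ edges.
\item \cite[Theorem~1]{CHK16}: Suppose that two graphs differ by one vertex or one edge. Run the greedy maximal independent set algorithm on both, with a common uniformly random order. The expected number of vertices whose status changes is at most $1$. We use only that the two outputs have expected symmetric difference at most $2$.
\end{itemize}

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
Restrict to the first $\min\{n,\lceil e^{6pk}/p\rceil\}$ vertices, giving all other items score zero. If any vertex is discarded, the new value of $L$ is at least $6pk/\mu\ge4k$, so the hypothesis $k\le(a-\eps)L$ still holds. We may thus assume that $e^{pk}\le d\le2e^{6pk}$. Below, $o(1)$ refers to $t_0\to\infty$, which forces $n,d,k\to\infty$.

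\emph{Random-order greedy.}
Let the seed be a uniformly random order of all items. Let $Y(G)$ be the solution obtained by accepting, in this order, each present item that conflicts with no accepted item. Let $y$ be its indicator vector. With probability $1-o(1)$,
\begin{equation}\label{eq:size}
 |Y|\ge(a-\eps/2)L\ge(1+\eps/2)k.
\end{equation}
For induced matchings, this holds because $Y$ is maximal. For independent sets, each vertex is accepted with conditional probability at least $d^{-1+\eps/2}$ while the current size is below $(1-\eps/2)L$. A binomial variable with parameters $n$ and $d^{-1+\eps/2}$ has mean $d^{\eps/2}/p\gg L$, so~\eqref{eq:size} follows from the Chernoff bound.

The solution $Y$ is the greedy maximal independent set of the conflict graph on the present items. Fix a pair $e$ with an endpoint $v$. For independent sets, the conflict graphs of $G+e$ and $G-e$ differ in one edge. For induced matchings, each arises from the conflict graph of $G-v$ by inserting at most $\deg_{G-e}(v)+1$ vertices. In both cases, $\E|Y(G+e)\triangle Y(G-e)|\le4(d+1)\le8d$. Therefore
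\[
 \Inf(y)\le4pn^2d=4d^3/p\le4d^3k.
\]

Let $D=\lceil d^7\rceil\le e^{50pk}$ and $f=\frac32y^{\le D}$. Then $\E\norm f^2\le\frac94\E\ind(G)\le64k$, since $\log d\le7pk$. Let $Z$ be the set of items at which $y^{\le D}$ and $y$ differ by more than $1/3$. By~\eqref{eq:truncate}, $\E|Z|\le36k/d^4$. Outside $Z$, items of $Y$ have score at least $1$, and all other items have score at most $1/2$. Hence $U\subseteq Z$ and $A\triangle Y\subseteq Z$.

An item of $(A\cup Y)\setminus\tilde A$ either lies in $Z$, or lies in $Y$ and conflicts with an item of $Z$. The items of $Y$ are vertex-disjoint. Writing $V(Z)$ for the set of vertices that occur in $Z$, we conclude that both $|A\setminus\tilde A|+|U|$ and $|Y\setminus\tilde A|$ are at most
\[
 \Xi=2|Z|+\sum_{v\in V(Z)}(1+\deg v).
\]
We have $\E\sum_v(1+\deg v)^2\le2nd^2\le2d^3k$. By the Cauchy--Schwarz inequality,
\[
 \E\,\Xi\le\frac{72k}{d^4}+\sqrt{\frac{72k}{d^4}\cdot2d^3k}=o(k).
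\]
Markov's inequality and~\eqref{eq:size} now show that $f$ is a $(k,\eta,64)$-optimizer when $t_0$ is large.

\emph{Exhaustive search.}
Instead, fix an order on the $k$-sets of items, and let $Y(G)$ be the first one that is a solution, or $\varnothing$ if none is. By~\eqref{eq:size}, $|Y|=k$ with probability $1-o(1)$. Suppose that $Y(G+e)\ne Y(G-e)$. Counting $\varnothing$ as last, the earlier of these two sets is a solution in only one of the two graphs. So either $e$ is an item of $Y(G+e)$, or $e$ is one of the at most $2k^2$ pairs spanned by the vertices of $Y(G-e)$. Summing over $e$ gives
\[
 \Inf(y)\le2k\,(k+2pk^2)\le4k^3.
\]
Let $f=\frac32y^{\le k^4}$, so that $\E\norm f^2\le\frac94k$, and define $Z$ as before. By~\eqref{eq:truncate}, $Z$ is empty with probability at least $1-36/k$. In that case $A=\tilde A=Y$ and $U=\varnothing$. So this $f$ is also a $(k,\eta,64)$-optimizer.
\end{proof}

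\section{Low-degree hardness: proof of Theorem~\ref{thm:lower}}\label{sec:lower}

\subsection{From polynomials to predictors}

Put $\Theta=2D\gamma/\delta\ge2$. If $pk>3\log d$, then~\eqref{eq:firstmoment} gives $\delta\le e^{-k}$. Thus $\log\Theta\ge k\ge pk$, and we are done. Assume from now on that $pk\le3\log d$, and set
\[
 \tau=\frac1{64\Theta},\qquad B=24\,\Theta(\log d)^3,\qquad H=\Theta.
\]

Write $G=G^\tau\cup S$, where $S$ is the graph of discarded tokens. Let $G'=G^\tau\cup S'$, where $S'$ is an independent copy of $S$. Then $G'\sim G(n,p)$, and the pairs $(G_e,G'_e)$ of edge indicators are independent over $e$. Since $\Prb[G_e=G_e'=0]=\exp(-\mu(2-e^{-\tau}))$, the correlation $\rho\in[0,1]$ of $G_e$ and $G_e'$ satisfies
\[
 1-\rho=\frac{1-\exp(-\mu(1-e^{-\tau}))}{p}\le\frac{\mu\tau}{p}\le2\tau.
\]
Expanding $f$ in the Fourier basis for each seed, we obtain
\[
 \E\norm{f(G)-f(G')}^2=2\sum_F(1-\rho^{|F|})\,\E\norm{\hat f(F)}^2\le4D\tau\gamma k=\frac{\delta k}{32}.
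\]
By Markov's inequality, the following three events hold together with probability at least $\delta-\delta/4-\delta/4=\delta/2$:
\begin{enumerate}
\item the set $\{j:f_j(G)\ge1\}$ contains a solution of size $k$;
\item $\norm{f(G)-f(G')}^2\le k/8$;
\item $\norm{f(G')}^2\le4\gamma k/\delta$.
\end{enumerate}

Represent each item by its smallest vertex. Let $I(G)$ be the set of representatives of the first solution as in (1), in some fixed order, or $\varnothing$ if there is none. This is an independent set of $G$. Let $P(G^\tau)$ be the set of representatives of the items with $f_j(G')\ge1/2$, or $\varnothing$ if this set has more than $B/p$ elements.

On event (3), the number of such items is at most $16\gamma k/\delta\le8\Theta k\le B/p$. On event (2), at most $k/2$ items have $f_j(G)\ge1$ and $f_j(G')<1/2$. Distinct items of a solution have distinct representatives. Therefore
\[
 \Prb\bigl[|I(G)\cap P(G^\tau)|\ge k/2\bigr]\ge\delta/2\ge1/\Theta\ge e^{-H}.
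\]
The seed and $S'$ are independent of $(G^\tau,G)$, so we can fix them while preserving this bound. Then $I$ is a selection rule and $P$ is a $B$-predictor. By Theorem~\ref{thm:predict}, either~\eqref{eq:budget} fails or $k/2$ is below the threshold of that theorem. That is,
\[
 \log\frac1p<\log(H+B^3)+C\log\frac1\tau\cdot\log\log d
 \qquad\text{or}\qquad
 \frac{pk}2<C\Bigl(\log\frac1\tau\cdot\log\log d+\log B\Bigr).
\]
Since $\Theta\ge2$, both right-hand sides are $O(\log\Theta\cdot\log\log d)$. This proves the theorem.\qed

\subsection{Proof of Corollary~\ref{cor:circuits}}

We use the theorem of Linial, Mansour, and Nisan~\cite{LMN93}. It states that a Boolean function of uniform bits, computed in size $N$ and depth $h$, has Fourier weight at most $2N\cdot2^{-D^{1/h}/20}$ above degree $D$.

Modify the circuit so that it outputs $\varnothing$ whenever its original output is not independent. Call the new output $X$, and let $x$ be its indicator vector. Write each edge indicator as the AND of its own block of $\log_2(1/p)$ uniform bits. As a function of these bits, each $x_v$ is computed in size $O(N)$ and depth $h+O(1)$. So for some $D=(O(\log N))^{h+O(1)}$, the degree-$D$ truncation of each $x_v$ has mean square error at most $n^{-3}$.

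Let $g_v$ be the conditional expectation of this truncation given $G$. A character on at most $D$ bits meets at most $D$ blocks, so $g_v$ has degree at most $D$ in the edge indicators. Conditional expectation is a contraction in $L^2$ and fixes $x_v$. Hence
\[
 \E\norm{g-x}^2\le n^{-2},\qquad \E\norm g^2\le\E|X|\le4(\log d)/p.
\]
With probability at least $1-4n^{-2}$, every $v\in X$ has $g_v\ge1/2$. Thus $2g$ is a $(\lceil\alpha L\rceil,\,1/3,\,O_\alpha(1))$-cover. Here $p\lceil\alpha L\rceil$ and $\log(1/p)$ are both $\Omega_{\alpha,\beta}(\log n)$, so Theorem~\ref{thm:lower} gives $\log D=\Omega_{\alpha,\beta}(\log n/\log\log n)$. Since $\log D=O(h\log\log N)$, the corollary follows.\qed

\end{document}
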